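# A Kuznecov formula for cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma\backslash X$ be a congruence locally symmetric space, and consider a totally geodesic cycle of codimension $c$ and finite volume, not necessarily compact. Under three explicit conditions on the underlying pair of groups, we prove that the squared periods of the Maass cusp forms of eigenvalue at most $T^2$ add up to Kuznecov's main term, of order $T^c$. The level is arbitrary and no local condition is imposed on the forms. The theorem covers orthogonal and unitary Gan–Gross–Prasad periods in every rank, and Galois periods of equal rank groups over imaginary quadratic fields. For orthogonal periods on $SL(n)$, the formula holds for all cycles exactly when the quadratic form is not split.

**Contents**

1. Introduction: 1.1 The mean square of automorphic periods; 1.2 The cuspidal Kuznecov formula; 1.3 Organization of the article.
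2. The mean square of cuspidal periods: 2.1 Notation; 2.2 Two inequalities; 2.3 Wave packets along a cycle; 2.4 The contribution of the cusps; 2.5 An operator with cuspidal image; 2.6 Examples; 2.7 Proof of Theorem 1.2.4.1.

## 1 Introduction

### 1.1 The mean square of automorphic periods

**1.1.1.** Let $M$ be a compact Riemannian manifold and $Y$ a closed submanifold of codimension $c\geq1$. Let $(\phi_j)$ be an orthonormal basis of Laplace eigenfunctions, with eigenvalues $\Lambda_j$. Zelditch's form of the Kuznecov sum formula [Zel92] is
$$\sum_{\Lambda_j\leq T^2}\Big|\int_Y\phi_j\Big|^2\sim C_c\operatorname{vol}(Y)\,T^c,\tag{1.1.1.1}$$
where $(2\pi)^cC_c$ is the volume of the unit ball of $\mathbb R^c$.

When $M$ is arithmetic and $Y$ comes from a subgroup, the summands are squares of automorphic periods. They are often central values of $L$-functions, cf. [II10]. In most such examples, however, neither $M$ nor $Y$ is compact. The problem is then to decide whether (1.1.1.1) holds with the sum restricted to cusp forms.

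**1.1.2.** For Weyl's law, the corresponding problem has two halves. The upper bound is due to Donnelly [Don82]. The lower bound is due to Müller [Mül07] for $SL(n)$ and to Lindenstrauss and Venkatesh [LV07] for split adjoint groups.

For periods, either half can fail. There are pairs of groups for which all cuspidal periods vanish [JR92, AGR93]. In the other direction, a non-compact cycle comes back very close to itself in the cusps, and we shall see that this can make the sum too large.

**1.1.3.** Good [Goo83] gives sum formulas for closed geodesics on surfaces with cusps, and Tsuzuki [Tsu09] treats totally geodesic divisors in real hyperbolic manifolds. In higher rank, the averages of Brumley–Marshall [BM20] and Nelson–Venkatesh [NV21] are taken on compact quotients. Getz and Hahn [GH15] apply the method of [LV07] to a different quantity, the integral of $|\phi_j|^2$ over a compact orbit. They note that an analogue of Donnelly's bound is missing for non-compact orbits.

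Truncation gives a meaning to the periods of Eisenstein series and to the associated trace formulas, cf. [Zyd22, CL26], but the resulting terms are hard to estimate at high frequency. Apart from periods that unfold to Whittaker functions, we know of no asymptotic formula for a non-compact cycle in higher rank in which the sum runs over all Maass cusp forms of a given level.

### 1.2 The cuspidal Kuznecov formula

**1.2.1. Cycles.** — Let $G$ be a simply connected semisimple group over $\mathbb Q$, with no $\mathbb Q$-simple factor that is compact over $\mathbb R$. Let $\Gamma\subset G(\mathbb Q)$ be a congruence subgroup. Let $X$ be the symmetric space of $G(\mathbb R)$, with the metric given by the Killing form.

Let $H\subset G$ be a connected reductive $\mathbb Q$-subgroup with anisotropic centre. Choose $o\in X$ whose Cartan involution preserves $H$. Let $K$ be its stabilizer and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition. The orbit $Y=H(\mathbb R)o$ is totally geodesic. Its tangent and normal spaces at $o$ give a decomposition $\mathfrak p=\mathfrak p_H\oplus\mathfrak v$. We assume $c=\dim\mathfrak v\geq1$.

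A *cycle* is a $\Gamma$-invariant measure $\delta=\sum m_{Y'}\delta_{Y'}$ on $X$. Here $Y'$ runs over finitely many $\Gamma$-orbits of translates $gY$ with $g\in G(\mathbb Q)$, the $m_{Y'}$ are complex numbers, and $\delta_{Y'}$ is the Riemannian measure of $Y'$. We put
$$\|\delta\|^2=\int_{\Gamma\backslash X}\sum|m_{Y'}|^2\,d\delta_{Y'}<\infty,\qquad \langle\phi,\delta\rangle=\int_{\Gamma\backslash X}\phi\,d\bar\delta .$$
By strong approximation, the adelic period over $H(\mathbb Q)\backslash H(\mathbb A)$ is the period along a cycle. From now on $(\phi_j)$ is an orthonormal basis of $L^2_{\rm cusp}(\Gamma\backslash X)$ made of eigenfunctions of the invariant differential operators.

**1.2.2. Three conditions.** — Let $A_H$ be a maximal $\mathbb Q$-split torus of $H$, with real Lie algebra $\mathfrak a_H$. For a representation $E$ of $A_H$, let $\Phi(E)$ be its weights, counted with multiplicity. For $\mu\in\mathfrak a_H$, and with $x_+=\max(x,0)$, put
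$$\varrho_H(\mu)=\sum_{\beta\in\Phi(\mathfrak h)}\beta(\mu)_+,\qquad \omega(\mu)=\sum_{\beta\in\Phi(\mathfrak g/\mathfrak h)}(\beta(\mu)-1)_+-\varrho_H(\mu).$$
Embed $A_H$ in a maximal $\mathbb Q$-split torus of $G$. Choose a system of simple roots for which $\mu$ is dominant, and let $\ell(\mu)$ be the largest value of a simple root on $\mu$. The function $\ell$ is continuous, positively homogeneous, and positive outside $0$. Our conditions are the following.

- **(A)** No non-zero element of $\mathfrak v$ commutes with $\mathfrak h$.
- **(B)** The set $\operatorname{Ad}(K)\mathfrak v$ has non-empty interior in $\mathfrak p$.
- **(C)** We have $\omega(\mu)<0$ whenever $0<\ell(\mu)\leq1$.

**Theorem 1.2.2.1.** (cf. Theorem 2.2.1.1) — *Assume (A), (B) and (C). For every congruence subgroup $\Gamma$ and every cycle $\delta$,*
$$\sum_{\Lambda_j\leq T^2}|\langle\phi_j,\delta\rangle|^2=C_c\|\delta\|^2\,T^c+o(T^c).\tag{1.2.2.1}$$

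Conditions (A) and (B) alone give a lower bound. In particular they imply that infinitely many cusp forms have a non-zero period along any given non-zero cycle.

The formula also gives the distribution of Hecke eigenvalues weighted by periods. Write $(\cdot,\cdot)$ for the Hermitian form on cycles attached to $\|\cdot\|$.

**Corollary 1.2.2.2.** — *Assume (A), (B) and (C). Let $t$ be a Hecke operator, and suppose that $t\phi_j=t_j\phi_j$ for all $j$. Then*
$$\sum_{\Lambda_j\leq T^2}t_j\,|\langle\phi_j,\delta\rangle|^2=C_c\,(t\delta,\delta)\,T^c+o(T^c).$$

**1.2.3. Examples.** — Let $E$ be an imaginary quadratic field.

**Theorem 1.2.3.1.** (cf. section 2.6) — *Conditions (A), (B), (C), and hence formula (1.2.2.1), hold in the following cases.*

1. *Gan–Gross–Prasad periods. Let $V'\subset V$ be non-degenerate spaces, with $V'$ isotropic and of codimension one. They are either quadratic with $\dim V'\geq3$, or Hermitian over $E$. Take $G=\operatorname{Spin}(V)\times\operatorname{Spin}(V')$, resp. $G=SU(V)\times SU(V')$, and let $H$ be the second factor embedded diagonally.*
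2. *Galois periods. Take $H$ simply connected semisimple such that $H(\mathbb R)$ has a compact Cartan subgroup, and $G=\operatorname{Res}_{E/\mathbb Q}H_E$. This includes unitary periods on $SL(n,E)$.*
3. *Hyperbolic manifolds. Take $G\supset H$ the spin groups of a rational quadratic space of signature $(n,1)$ and of a rational subspace of signature $(m,1)$, with $2\leq m<n$.*
4. *Orthogonal periods. Take $G=SL(n)$ with $n\geq3$, and $H=SO(Q)$ with $Q$ of Witt index less than $\lfloor n/2\rfloor$.*

**1.2.4. The split orthogonal case.** — The restriction in the last example is necessary.

**Theorem 1.2.4.1.** (cf. section 2.7) — *Let $G=SL(n)$ with $n\geq3$, and $H=SO(Q)$ with $Q$ of Witt index $\lfloor n/2\rfloor$. Then (1.2.2.1) is false for some congruence subgroup and some cycle.*

Here (A) and (B) hold, and the maximum of $\omega$ on $\{\ell\leq1\}$ is $0$. The failure comes from a second contribution of order $T^c$, which escapes into the cusp as $T$ grows.

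**Remark 1.2.4.2.** — The other two conditions cannot be dropped either. The pair $(SL(3),SL(2))$ satisfies (B) and (C), and the pair $(SL(2n),Sp(2n))$, $n\geq2$, satisfies (A) and (C). In both cases all cuspidal periods vanish [AGR93, JR92]. We do not claim that the conditions are necessary for each individual pair. We obtain no error term, and we do not treat cycles of infinite volume, such as those of linear periods.

### 1.3 Organization of the article

**1.3.1.** Section 2.1 fixes notation. Section 2.2 reduces the main theorem to two inequalities. In section 2.3 we smooth a compact piece of the cycle at scale $1/T$. We show that, asymptotically, the resulting function is uncorrelated with its images under wave operators.

Section 2.4 proves the upper bound by counting branches of the cycle in the cusps. Section 2.5 proves the lower bound by combining section 2.3 with the operator of Lindenstrauss and Venkatesh. Neither argument requires an estimate for Eisenstein series. The last two sections prove Theorems 1.2.3.1 and 1.2.4.1.

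## 2 The mean square of cuspidal periods

### 2.1 Notation

**2.1.1.** An integral over $\Gamma\backslash X$ means $[\Gamma:\Gamma']^{-1}$ times the integral over $\Gamma'\backslash X$, for a torsion-free subgroup $\Gamma'$ of finite index. With this convention the usual unfolding holds. The translates occurring in a cycle form a locally finite family, because $H$ is reductive and defined over $\mathbb Q$.

After moving $o$ inside $Y$, we assume $\mathfrak a_H\subset\mathfrak p_H$. Throughout, $T\geq 2$. Implied constants never depend on $T$ or on the variable $\mu\in\mathfrak a_H$.

**2.1.2. The spherical transform.** — Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, with Weyl group $W$. We identify $\mathfrak a$ with its dual. Put $d=\dim X$ and $r=\dim\mathfrak a$. Let $\mathrm a(g)\in\mathfrak a$ be the Iwasawa projection for the decomposition $KAN$, and let
$$\varphi_\lambda(g)=\int_Ke^{\langle i\lambda-\rho,\,\mathrm a(gk)\rangle}dk$$
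be the spherical function. We use the following facts, cf. [Hel84, ch. IV], [Hel94, ch. III] and [DKV79, §3].

- The spherical transform $f\mapsto\hat f$ identifies the smooth compactly supported $K$-biinvariant functions with the space $PW$ of $W$-invariant Paley–Wiener functions on $\mathfrak a_{\mathbb C}$. The radius of the support is the exponential type. Compactly supported biinvariant distributions correspond in the same way to $W$-invariant entire functions of exponential type and polynomial growth.
- The inversion formula is $f(g)=\int_{\mathfrak a}\hat f(\lambda)\varphi_\lambda(g)\operatorname{pl}(\lambda)\,d\lambda$.
- The function $T^{r-d}\operatorname{pl}(T\lambda)$ is $O((1+|\lambda|)^{d-r})$. On compact sets of regular elements it is bounded with all its derivatives. There it converges to a constant multiple of the Jacobian of polar coordinates on $\mathfrak p$.

The form $\phi_j$ has a parameter $\lambda_j\in\mathfrak a_{\mathbb C}$, and $\Lambda_j=|\rho|^2+\langle\lambda_j,\lambda_j\rangle$.

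**2.1.3. Kernels.** — Fix $h\in PW$, of type $R$. We also view $h$ as a $K$-invariant function on $\mathfrak p$. Let $k_T$ be the function with transform $h(\lambda/T)$. We write $k_T\eta$ for the convolution of a measure $\eta$ on $X$ with $k_T$, and $k_T^*$ for the adjoint kernel.

**Lemma 2.1.3.1.** — *The kernel $k_T$ is supported in the ball of radius $R/T$. Its derivatives of order $j$ are $O(T^{d+j})$. Uniformly for $\zeta$ in bounded subsets of $\mathfrak p$,*
$$T^{-d}k_T(e^{\zeta/T})\longrightarrow(2\pi)^{-d}\int_{\mathfrak p}h(\xi)e^{i\langle\xi,\zeta\rangle}d\xi .$$

**Proof.** — The support is given by the Paley–Wiener theorem. The bounds follow from the inversion formula, since the derivatives of order $j$ of $\varphi_\lambda$ are locally $O((1+|\lambda|)^j)$. We have $\varphi_{T\lambda}(e^{\zeta/T})\to\int_Ke^{i\langle\operatorname{Ad}(k)\lambda,\zeta\rangle}dk$. Dominated convergence then gives the limit, up to a constant independent of $h$. The constant is fixed by $\int k_T=h(\pm i\rho/T)\to h(0)$. □

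### 2.2 Two inequalities

**2.2.1.** For a cycle $\delta$, put
$$S_h(T)=\sum_j|h(\lambda_j/T)|^2\,|\langle\phi_j,\delta\rangle|^2,\qquad \mathcal I(h)=(2\pi)^{-c}\int_{\mathfrak v}|h(\xi)|^2d\xi .$$

**Theorem 2.2.1.1.** —

1. *Under (A) and (B), we have $\liminf T^{-c}S_h(T)\geq\mathcal I(h)\|\delta\|^2$.*
2. *Under (C), we have $\limsup T^{-c}S_h(T)\leq\mathcal I(h)\|\delta\|^2$.*
3. *In all cases $S_h(T)\ll_\varepsilon T^{c+\kappa+\varepsilon}$, where $\kappa=\max_{\ell(\mu)\leq1}\omega(\mu)$.*

Assertions 2 and 3 are proved in § 2.4.3, and assertion 1 in § 2.5.2. We first deduce the results of § 1.2.2.

**2.2.2. Proof of Theorem 1.2.2.1 and of its corollary.** — Let $g$ be an even Paley–Wiener function on $\mathbb C$. Then $h(\lambda)=g(\sqrt{\langle\lambda,\lambda\rangle})$ belongs to $PW$.

Put $r_j=\sqrt{\Lambda_j-|\rho|^2}$, which is a non-negative real number for all but finitely many $j$. Discard the exceptions. Let $m_T$ be the measure on $[0,\infty)$ with mass $T^{-c}|\langle\phi_j,\delta\rangle|^2$ at $r_j/T$, and let $m=cC_c\|\delta\|^2x^{c-1}dx$.

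By Theorem 2.2.1.1, $\int|g|^2dm_T\to\int|g|^2dm$ for every $g$. By polarization, $\int g_1|g|^2dm_T\to\int g_1|g|^2dm$ for every even Paley–Wiener function $g_1$. These $g_1$ are uniformly dense in $C_0([0,\infty))$. Choosing $g$ without zeros on $[0,2]$, we find that $m_T\to m$ vaguely on $[0,2)$. Since $m$ has no atoms, this gives (1.2.2.1).

For the corollary, note that $t^*\delta$ is a cycle and that $\langle\phi_j,t^*\delta\rangle=t_j\langle\phi_j,\delta\rangle$. It suffices to polarize (1.2.2.1). □

### 2.3 Wave packets along a cycle

**2.3.1.** A *trigonometric multiplier* is a $W$-invariant finite sum
$$a(\lambda)=\sum_{Z\in\mathfrak a}a_Ze^{i\langle\lambda,Z\rangle}.$$
We put $\tau(a)=a_0$. By § 2.1.2, $a$ defines a convolution operator, still denoted by $a$. It commutes with $G(\mathbb R)$, is bounded on $L^2(X)$, and enlarges supports by a bounded amount.

Let $Y_1,Y_2$ be $G(\mathbb R)$-translates of $Y$ and let $f_i\in C_c^\infty(Y_i)$. Put
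$$v_i=T^{-c/2}k_T(f_i\delta_{Y_i})\in L^2(X).$$

**Proposition 2.3.1.1.** — *Suppose that $a=1$, or that (A) and (B) hold. As $T\to\infty$,*
$$\langle av_1,v_2\rangle\longrightarrow\begin{cases}\tau(a)\,\mathcal I(h)\int_{Y_1}f_1\bar f_2&\text{if }Y_1=Y_2,\\0&\text{otherwise.}\end{cases}$$

The proof occupies the next three paragraphs. We may assume $Y_1=Y$.

**2.3.2. The case $a=1$.** — Suppose $Y_2\neq Y$. Lemma 2.1.3.1, applied to $k_T^**k_T$, gives
$$|\langle v_1,v_2\rangle|\ll\operatorname{vol}\{y\in\operatorname{supp}f_1: \operatorname{dist}(y,Y_2)\leq2R/T\}.$$
This tends to $0$, because $Y\cap Y_2$ has measure zero in $Y$.

Suppose $Y_2=Y$. In normal coordinates on $Y$, there is $F\in C_c^\infty(\mathfrak p_H)$ with $F(0)=\int f_1\bar f_2$ such that, for every smooth compactly supported biinvariant $f$,
$$\langle f(f_1\delta_Y),f_2\delta_Y\rangle=\int_{\mathfrak p_H}F(\zeta)f(e^\zeta)\,d\zeta=\int_{\mathfrak a}\hat f(\lambda)\,\mu_{12}(\lambda)\,d\lambda .$$
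Here
$$\mu_{12}(\lambda)=\operatorname{pl}(\lambda)\int_{\mathfrak p_H}F(\zeta)\varphi_\lambda(e^\zeta)\,d\zeta .\tag{2.3.2.1}$$
Rescale $\zeta$ and apply Lemma 2.1.3.1 and Fourier inversion. For every $h'\in PW$ we get
$$T^{-c}\int_{\mathfrak a}h'(\lambda/T)\mu_{12}(\lambda)\,d\lambda\longrightarrow F(0)\,(2\pi)^{-c}\int_{\mathfrak v}h'(\xi)\,d\xi .\tag{2.3.2.2}$$
Take $h'$ equal to $|h|^2$ on $\mathfrak a$. This proves the proposition for $a=1$. In particular the $v_i$ are bounded in $L^2(X)$.

**2.3.3. Distinct translates.** — Let $H^+$ be the identity component of $H(\mathbb R)$. It acts transitively on $Y$.

**Lemma 2.3.3.1.** — *Under (A), the only translate of $Y$ that is stable under $H^+$ is $Y$ itself.*

**Proof.** — Let $Y_2$ be such a translate. The nearest point projection onto $Y_2$ is $H^+$-equivariant and $1$-Lipschitz. Write the image of $o$ as $e^Vo$, with $V\in\mathfrak p$. Equivariance shows that $V$ commutes with $\mathfrak h\cap\mathfrak k$.

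For $\zeta\in\mathfrak p_H$, the associated Killing field has length $|\zeta|$ at $o$ and $|\cosh(\operatorname{ad}V)\zeta|$ at $e^Vo$. By the Lipschitz property, the second length is at most the first. Since $\operatorname{ad}V$ is symmetric, this forces $[V,\zeta]=0$.

Thus $V$ commutes with $\mathfrak h$, and so does its component in $\mathfrak v$. By (A), $V\in\mathfrak p_H$. So $Y_2$ meets $Y$, hence contains it, and the two have the same dimension. □

Now suppose $Y_2\neq Y$. By the lemma, the stabilizer of $Y_2$ in $H^+$ has smaller dimension than $H^+$. Given $m\geq1$ and $\varepsilon>0$, we can therefore choose $g_1,\dots,g_m\in H^+$ such that the $g_iY_2$ are distinct and $\|g_i^{-1}f_1-f_1\|_{L^2(Y)}\leq\varepsilon$. By § 2.3.2,
$$\limsup\|g_i^{-1}v_1-v_1\|\ll\varepsilon,\qquad \limsup\Big\|\frac1m\sum_ig_iv_2\Big\|\ll m^{-1/2}.$$
Since $a$ commutes with $g_i$, we have $\langle av_1,g_iv_2\rangle=\langle ag_i^{-1}v_1,v_2\rangle$. Averaging over $i$ gives
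$$\limsup|\langle av_1,v_2\rangle|\ll\varepsilon+m^{-1/2},$$
with a constant independent of $m$ and $\varepsilon$. The limit is therefore $0$.

**2.3.4. Equal translates.** — Suppose $Y_2=Y$. By § 2.3.2 we may assume $\tau(a)=0$. We must show that
$$T^{-c}\int_{\mathfrak a}a(\lambda)\,|h(\lambda/T)|^2\mu_{12}(\lambda)\,d\lambda\longrightarrow0 .\tag{2.3.4.1}$$

Let $\mathcal Z\subset\mathfrak a$ be the union of the root hyperplanes and of the hyperplanes $Z^\perp$ with $a_Z\neq0$. It is the zero set of a non-zero $W$-invariant polynomial. The $K$-invariant extension of this polynomial to $\mathfrak p$ does not vanish identically on $\mathfrak v$, by (B). So, given $\varepsilon>0$, there is a $W$-invariant $\theta\in C_c^\infty(\mathfrak a\smallsetminus\mathcal Z)$ with
$$0\leq\theta\leq1,\qquad\int_{\mathfrak v}(1-\theta)|h|^2\leq\varepsilon .$$
We split (2.3.4.1) according to $1=(1-\theta)(\lambda/T)+\theta(\lambda/T)$.

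Define $\mu_{11}$ and $\mu_{22}$ as in (2.3.2.1). Since $\varphi_\lambda$ is positive definite, they are non-negative and $|\mu_{12}|^2\leq\mu_{11}\mu_{22}$. As $\theta$ is a uniform limit of elements of $PW$, formula (2.3.2.2) for $\mu_{ii}$ extends to $h'=(1-\theta)|h|^2$. By Cauchy–Schwarz, the first part of (2.3.4.1) has upper limit $O(\varepsilon)$.

For the second part, insert (2.3.2.1) and the integral formula for $\varphi_\lambda$, and replace $\lambda$ by $T\lambda$. We obtain $T^{d-c}$ times a finite sum of oscillatory integrals over a compact subset of $\mathfrak a\times K\times\mathfrak p_H$. The amplitudes are bounded with all their derivatives. The phases are $T\Psi$, where
$$\Psi(\lambda,k,\zeta)=\langle\lambda,Z\rangle+\langle\lambda,\mathrm a(e^\zeta k)\rangle,\qquad a_Z\neq0 .$$

We claim that $\Psi$ has no critical point with $\lambda\notin\mathcal Z$. For regular $\lambda$, the critical points of $k\mapsto\langle\lambda,\mathrm a(e^\zeta k)\rangle$ are the $k$ such that $\zeta'=\operatorname{Ad}(k^{-1})\zeta$ lies in $\mathfrak a$, cf. [DKV83, §5]. At such a point, $\mathrm a(e^{s\zeta}k)=s\zeta'$ for all real $s$. Vanishing of the derivative in $\lambda$ gives $\zeta'=-Z$. Vanishing of the derivative along the ray through $\zeta$ gives $\langle\lambda,\zeta'\rangle=0$. Hence $\lambda\in Z^\perp$, which proves the claim.

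By integration by parts, the second part is $O(T^{-n})$ for every $n$. This proves (2.3.4.1) and Proposition 2.3.1.1. □

**2.3.5. Passage to the quotient.** — Let $\mathcal Y$ be the disjoint union of the distinct translates $gY$, $g\in G(\mathbb Q)$. Let $\mathcal D=L^2(\Gamma\backslash\mathcal Y)$, and let $\mathcal D_c$ be the dense subspace of smooth compactly supported functions.

We regard an element of $\mathcal D_c$ as a $\Gamma$-invariant measure on $X$. Cycles belong to $\mathcal D$, and the inner product of $\mathcal D$ extends $(\cdot,\cdot)$. Hecke operators act on $\mathcal D$ as a $*$-algebra of bounded operators. They preserve $\mathcal D_c$, and they commute with $k_T$ and $a$.

**Corollary 2.3.5.1.** — *Let $\eta\in\mathcal D_c$, and let $\eta'$ be a cycle or an element of $\mathcal D_c$. Under the hypotheses of Proposition 2.3.1.1,*
$$T^{-c}\langle a\,k_T\eta,k_T\eta'\rangle_{\Gamma\backslash X}\longrightarrow\tau(a)\,\mathcal I(h)\,(\eta,\eta').$$

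**Proof.** — Write $\eta=\sum_{\gamma\in\Gamma}\gamma\eta_0$, where $\eta_0$ is a finite sum of measures $f\delta_{Y'}$ with $f\in C_c^\infty(Y')$. Unfolding gives $\langle ak_T\eta_0,k_T\eta'\rangle_X$. Only a fixed compact part of $\eta'$ contributes, so the proposition applies to each of finitely many terms. □

### 2.4 The contribution of the cusps

**2.4.1. Decay of cusp forms.** — The first lemma is the classical proof of rapid decay, with the dependence on $T$ made explicit.

**Lemma 2.4.1.1.** — *Let $C\subset X$ be compact. There is $B>0$ such that, for all $j\geq0$, $\mu\in\mathfrak a_H$, $x\in e^\mu C$ and $\phi\in L^2_{\rm cusp}(\Gamma\backslash X)$,*
$$|k_T^*\phi(x)|\ll_jT^{d+j}e^{(B-j)\ell(\mu)}\|\phi\| .$$

**Proof.** — View $F=k_T^*\phi$ as a function on $\Gamma\backslash G(\mathbb R)$. Write $x=go$ with $e^{-\mu}g$ bounded.

For $u$ in a fixed compact set, the number of $\gamma\in\Gamma$ that move $ux$ by a bounded distance is $O(e^{B\ell(\mu)})$ for some $B$. Indeed, their matrix entries have bounded denominators and size $e^{O(|\mu|)}$. By Lemma 2.1.3.1 and Cauchy–Schwarz, the right derivatives of order $j$ of $F$ at $ug$ are then $O(T^{d+j}e^{B\ell(\mu)}\|\phi\|)$. This settles the case $\mu=0$.

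If $\mu\neq0$, let $U$ be the unipotent radical of the maximal $\mathbb Q$-parabolic subgroup attached to a simple root that realizes $\ell(\mu)$. The function $u\mapsto F(ug)$ has mean zero on the compact connected manifold $(\Gamma\cap U)\backslash U(\mathbb R)$. So do its derivatives along left invariant vector fields. By induction, its supremum is bounded by a constant times the supremum of its derivatives of order $j$.

Differentiating along a root vector $e$ of $U$ amounts to differentiating $F$ on the right along $\operatorname{Ad}(g^{-1})e$. This vector has norm $O(e^{-\ell(\mu)})$, and the lemma follows. □

By reduction theory for $H$ [Bor69], there are a compact set $C\subset X$, a subset $\mathcal L$ of a lattice in $\mathfrak a_H$, and sets
$$\Omega_\mu\subset Y\cap e^\mu C,\qquad\operatorname{vol}(\Omega_\mu)\ll e^{-\varrho_H(\mu)}\qquad(\mu\in\mathcal L)\tag{2.4.1.1}$$
with the following property. The support of $\delta$ in $\Gamma\backslash\mathcal Y$ is covered by the images of the $g\Omega_\mu$, with $g$ in a finite subset of $G(\mathbb Q)$. The $\Omega_\mu$ are obtained by cutting a Siegel set into boxes of bounded size in the torus direction.

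For a measure $\eta$ with bounded density with respect to $|\delta|$, put
$$\|k_T\eta\|_{\rm cusp}=\sup\big\{|\langle k_T^*\phi,\eta\rangle| : \phi\in L^2_{\rm cusp}(\Gamma\backslash X),\ \|\phi\|=1\big\}.$$
This is finite by the lemma, applied to the groups $g^{-1}\Gamma g$. It is a seminorm in $\eta$, and it is at most $\|k_T\eta\|$. Parseval's formula gives
$$S_h(T)=\|k_T\delta\|^2_{\rm cusp}.\tag{2.4.1.2}$$

**2.4.2. Counting branches.** —

**Lemma 2.4.2.1.** — *Let $C\subset X$ be compact, $\mu\in\mathfrak a_H$ and $x\in e^\mu C$. The number of translates $\gamma Y$, $\gamma\in\Gamma$, such that $\gamma(Y\cap e^\mu C)$ meets the ball $B(x,R/T)$ is*
$$\ll\prod_{\beta\in\Phi(\mathfrak g/\mathfrak h)}\max\big(1,e^{\beta(\mu)}/T\big).$$

**Proof.** — It suffices to show that every sequence of triples $(\mu,T,x)$ has a subsequence along which the bound holds.

Fix a faithful rational representation $G\subset GL(E_0)$ and a rational basis of weight vectors for $A_H$. Along a subsequence, each weight $\beta$ of $\operatorname{End}(E_0)$ either stays bounded on $\mu$ or tends to $\pm\infty$. After changing $\mu$ by a bounded amount and enlarging $C$, we may assume that the bounded weights vanish on $\mu$.

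Choose a cocharacter of $A_H$ on which all these weights have the same signs as on $\mu$. It defines a parabolic $\mathbb Q$-subgroup $P=MU$ of $G$, with $M$ stable under the Cartan involution. It also defines the parabolic subgroup $M_HU_H=P\cap H$ of $H$.

For each $\gamma$ being counted, $e^{-\mu}\gamma e^\mu$ is bounded. The entries of $\gamma$ have bounded denominators. Far enough along the sequence, its entries of negative weight therefore vanish, and those of weight zero lie in a finite set. So $\gamma=mu$, where $m$ lies in a fixed finite subset of $M(\mathbb Q)$ and $u\in U(\mathbb Q)$ has bounded denominators. The translate $\gamma Y$ is determined by $m$ and the coset $uU_H$.

Let $\mathfrak s$ be a rational $A_H$-stable complement of $\mathfrak u_H$ in $\mathfrak u$. The exponential induces an $A_H$-equivariant $\mathbb Q$-isomorphism $\mathfrak s\to U/U_H$. Indeed, the cocharacter contracts both sides to a point, and the map is an isomorphism on tangent spaces there. In these coordinates, $uU_H$ belongs to a fixed lattice of $\mathfrak s(\mathbb Q)$.

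The decomposition $X=U(\mathbb R)\times M(\mathbb R)o$ gives a smooth $U(\mathbb R)$-equivariant map
$$\pi:X\to U(\mathbb R)/U_H(\mathbb R).$$
It sends $Y=U_H(\mathbb R)M_H(\mathbb R)o$ to the base point.

Put $u'=e^{-\mu}ue^\mu$ and $x'=m^{-1}e^{-\mu}x$. The point $x'$ is bounded, and by hypothesis it lies within $R/T$ of $u'Y$. So $u'U_H$ lies within $O(1/T)$ of $\pi(x')$. The coordinate of weight $\beta$ of $u$ is thus confined to an interval of length $O(e^{\beta(\mu)}/T)$. Counting lattice points in this box gives the bound. □

**2.4.3. Proof of assertions 2 and 3 of Theorem 2.2.1.1.** — Let $\eta_\mu$ be a measure with bounded density with respect to $|\delta|$, supported in $\Gamma\backslash\mathcal Y$ on the image of $g\Omega_\mu$. After conjugating $\Gamma$, we may assume $g=1$. We have two estimates for $\eta_\mu$.

First, (2.4.1.1) gives $\|k_T\eta_\mu\|_{L^1}\ll e^{-\varrho_H(\mu)}$. Each translate of $Y$ contributes $O(T^d\cdot T^{-\dim Y})=O(T^c)$ to a value of $k_T\eta_\mu$. So Lemma 2.4.2.1 gives
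$$\|k_T\eta_\mu\|_\infty\ll T^c\prod_{\beta\in\Phi(\mathfrak g/\mathfrak h)}\max\big(1,e^{\beta(\mu)}/T\big).$$
Multiplying the two bounds, we get
$$\|k_T\eta_\mu\|^2_{\rm cusp}\ll T^{\,c+\omega(\mu/\log T)}.\tag{2.4.3.1}$$

Second, fix $\varepsilon>0$ and suppose that $\ell(\mu)\geq(1+\varepsilon)\log T$. Lemma 2.4.1.1 with $j$ large gives
$$\|k_T\eta_\mu\|_{\rm cusp}\ll_\varepsilon e^{-\ell(\mu)}.\tag{2.4.3.2}$$
The sum of these bounds over all such $\mu$ is $O(T^{-1/2})$.

Only a power of $\log T$ values of $\mu$ remain. Summing (2.4.3.1) over them proves assertion 3, by the continuity of $\omega$.

Now assume (C). Near $0$ we have $\omega=-\varrho_H$, which is homogeneous. By compactness, there is $\varepsilon>0$ such that $\omega\leq-\varepsilon\ell$ on $\{\ell\leq1+\varepsilon\}$. In the remaining range, (2.4.3.1) is therefore $O(T^ce^{-\varepsilon\ell(\mu)})$.

Given $n$, choose $f\in C_c^\infty(\Gamma\backslash X)$ with $0\leq f\leq1$ and $f=1$ on the images of the $g\Omega_\mu$ with $\ell(\mu)\leq n$. Then $(1-f)\delta$ is a sum of measures $\eta_\mu$ with $\ell(\mu)>n$. By Corollary 2.3.5.1 for $a=1$,
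$$\limsup T^{-c/2}\|k_T\delta\|_{\rm cusp}\leq\mathcal I(h)^{1/2}\|f\delta\|+O\Big(\sum_{\mu\in\mathcal L,\ \ell(\mu)>n}e^{-\varepsilon\ell(\mu)/2}\Big).$$
Let $n\to\infty$ and use (2.4.1.2). This proves assertion 2. □

### 2.5 An operator with cuspidal image

**2.5.1.** By strong approximation, $\Gamma\backslash X=G(\mathbb Q)\backslash G(\mathbb A)/KK_f$ for a compact open subgroup $K_f$. For each standard maximal $\mathbb Q$-parabolic subgroup $P=MU$, fix a non-trivial central $\mathbb Q$-cocharacter $\varpi$ of $M$.

Choose a large prime $p$ at which $G$ splits. Then $K_f=K_pK^p$, with $K_p$ hyperspecial and in good position with respect to these $M$. The Satake isomorphism identifies the spherical Hecke algebra $\mathcal H_p$ with $\mathbb C[X_*]^{W_p}$, where $X_*$ is the cocharacter lattice over $\mathbb Q_p$ and $W_p$ is the Weyl group.

The following construction is due to Lindenstrauss and Venkatesh [LV07]. We include it because they work with split groups and because we need property 2.

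**Lemma 2.5.1.1.** — *There are a finitely generated $W$-stable subgroup $L\subset\mathfrak a$ and an element $\aleph$ of $\mathcal A=\mathbb C[L]^W\otimes\mathcal H_p$ with the following properties. Here $\mathbb C[L]^W$ is viewed as an algebra of trigonometric multipliers.*

1. *For $F\in C_c^\infty(\Gamma\backslash X)$, the function $\aleph F$ is cuspidal.*
2. *The specialization of $\aleph$ at any character of $\mathcal H_p$ is a non-zero element of $\mathbb C[L]$.*

**Proof.** — Fix $P$. The set $P(\mathbb A_f)\backslash G(\mathbb A_f)/K_f$ is finite, with representatives $g_i$ that are trivial at $p$. Choose a power $q=p^e>1$ such that the component of $\varpi(q)$ away from $p$ and $\infty$ lies in every $g_iK_fg_i^{-1}$. This component then acts trivially, by left translation, on all constant terms $F_P$.

For $v=\infty,p$, let $L_v$ be left translation by $\varpi(q)_v$, normalized by the square root of the modulus character of $P$. As $\varpi(q)\in M(\mathbb Q)$, the product formula gives $L_\infty L_pF_P=F_P$.

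On left $U(\mathbb Q_v)$-invariant spherical functions, the spherical algebra of $G(\mathbb Q_v)$ acts through that of $M(\mathbb Q_v)$, by the constant term map. This map preserves spherical transforms. The operator $L_v$ belongs to the spherical algebra of $M(\mathbb Q_v)$. At $\infty$ its transform is $e^{\pm i\langle\lambda,Z_P\rangle}$, where $Z_P\in\mathfrak a$ is conjugate to $(\log q)\varpi$. At $p$ it is the monomial $[\pm e\varpi]$. Hence $L_\infty$ and $L_p^{-1}$ are roots, respectively, of
$$Q_\infty(x)=\prod_{Z\in\pm WZ_P}\big(x-e^{i\langle\lambda,Z\rangle}\big),\qquad Q_p(x)=\prod_{\nu\in\pm W_pe\varpi}\big(x-[\nu]\big).$$

Let $L$ be generated by all the $WZ_P$. Both polynomials then belong to $\mathcal A[x]$. Their resultant
$$\aleph_P=\prod_{Z,\nu}\big(e^{i\langle\lambda,Z\rangle}-[\nu]\big)$$
lies in the ideal they generate. Since $L_\infty=L_p^{-1}$ on constant terms, $\aleph_P$ kills $F_P$. So $\aleph=\prod_P\aleph_P$ satisfies 1. It satisfies 2 because every $Z$ is non-zero and $\mathbb C[L]$ is a domain. □

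**2.5.2. Proof of assertion 1 of Theorem 2.2.1.1.** — Let $\Theta$ be the compact torus dual to $L$. Let $\Sigma$ be the spectrum of $\mathcal H_p$ acting on $\mathcal D$, which is compact. Elements of $\mathcal A$ define continuous functions on $\Theta\times\Sigma$, and the adjoint corresponds to complex conjugation. The map $\tau:\mathcal A\to\mathcal H_p$ is integration over $\Theta$.

Choose $B\geq\sup|\aleph|^2$, and put
$$b_n=1-(1-\aleph\aleph^*/B)^n\in\mathcal A .$$
This is a self-adjoint multiple of $\aleph$, with values in $[0,1]$. It tends to $1$ outside the zero set of $\aleph$. By property 2, this zero set meets each $\Theta\times\{t\}$ in a set of Haar measure zero. So $\tau(b_n)$ and $\tau(b_n^2)$ tend boundedly to $1$ on $\Sigma$. They therefore tend strongly to the identity of $\mathcal D$.

Let $\eta\in\mathcal D_c$ be non-zero, and put $w_T=b_nk_T\eta$. This function is compactly supported and, by property 1, cuspidal. Hence
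$$|\langle w_T,k_T\delta\rangle|^2\leq\|w_T\|^2S_h(T).$$
Hecke operators preserve $\mathcal D_c$, so Corollary 2.3.5.1 gives
$$T^{-c}\langle w_T,k_T\delta\rangle\to\mathcal I(h)(\tau(b_n)\eta,\delta),\qquad T^{-c}\|w_T\|^2\to\mathcal I(h)(\tau(b_n^2)\eta,\eta).$$
We may assume $\mathcal I(h)>0$. Letting first $T$ and then $n$ tend to infinity, we obtain
$$\liminf T^{-c}S_h(T)\geq\mathcal I(h)\,|(\eta,\delta)|^2/\|\eta\|^2 .$$
Finally let $\eta\to\delta$ in $\mathcal D$. □

### 2.6 Examples

**2.6.1.** We prove Theorem 1.2.3.1. In each case the centralizer of $\mathfrak h$ in $\mathfrak g$ is zero or the Lie algebra of a compact group. So (A) holds.

Suppose that $\mathfrak g/\mathfrak h$ has the same non-zero weights as $\mathfrak h\oplus E_1$, for some representation $E_1$ of $A_H$. Then
$$\omega(\mu)=\sum_{\beta\in\Phi(E_1)}(\beta(\mu)-1)_+-\sum_{\beta\in\Phi(\mathfrak h)}\min(1,\beta(\mu)_+).\tag{2.6.1.1}$$
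We also use the following remark. If $\mu_1\geq\dots\geq\mu_s\geq0$ have consecutive differences at most $1$, then
$$\mu_i-\mu_s=\sum_{j>i}(\mu_{j-1}-\mu_j)\leq\sum_{j>i}\min(1,\mu_i-\mu_j).\tag{2.6.1.2}$$

**2.6.2. Gan–Gross–Prasad periods.** — Here $\mathfrak p$ consists of pairs of real, resp. complex, matrices of sizes $(a+1)\times b$ and $a\times b$. The space $\mathfrak v$ consists of the pairs $(\xi,-t\xi')$, where $\xi'$ is $\xi$ without its last row and $t>0$ is a constant.

The difference $\xi^*\xi-\xi'^*\xi'$ is an arbitrary non-negative matrix of rank at most one. Thus every strictly interlacing pair of sequences of singular values occurs. This gives (B).

For (C), take $E_1=V'$. Let $s$ be the Witt index of $V'$, and let $\pm\mu_1,\dots,\pm\mu_s$ be the corresponding eigenvalues of $\mu$, ordered as above. If $\ell(\mu)\leq1$, consecutive differences are at most $1$, and $\mu_s\leq1$. So $(\mu_i-1)_+\leq\mu_i-\mu_s$.

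The weights $\mu_i$ of $V'$ and $\mu_i-\mu_j$ of $\mathfrak h$ have the same multiplicity. By (2.6.1.2), the first sum in (2.6.1.1) is at most the part of the second sum that comes from the $\mu_i-\mu_j$. At least one of the weights $\mu_1+\mu_2$, $\mu_1$, $2\mu_1$ remains, so $\omega(\mu)<0$ for $\mu\neq0$.

**2.6.3. Galois periods and hyperbolic manifolds.** — In the Galois case, $G(\mathbb R)=H(\mathbb C)$ and $\mathfrak v=i(\mathfrak h\cap\mathfrak k)$. If $\mathfrak t\subset\mathfrak h\cap\mathfrak k$ is a Cartan subalgebra of $\mathfrak h$, then $i\mathfrak t$ is maximal abelian in $\mathfrak p$. This gives (B). Formula (2.6.1.1) with $E_1=0$ gives (C).

In the hyperbolic case, (B) holds because the real rank is one. All non-zero weights of $\mathfrak g$ take the values $\pm\ell(\mu)$ on $\mu$. So $\omega(\mu)=-(m-1)\ell(\mu)$ when $\ell(\mu)\leq1$.

**2.6.4. Orthogonal periods.** — In an orthogonal basis for $Q$, the space $\mathfrak v$ contains the traceless diagonal matrices. This gives (B).

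Let $s$ be the Witt index, and put $m=n-2s$. The weights of $E_1$ are the $\pm2\mu_i$. The non-zero weights of $\mathfrak h$ are the $\pm\mu_i\pm\mu_j$, and the $\pm\mu_i$ with multiplicity $m$.

Let $\ell(\mu)\leq1$. If $m\geq1$, then $\mu_s\leq1$, and by (2.6.1.2)
$$(2\mu_i-1)_+\leq2(\mu_i-\mu_s)+\mu_s\leq\sum_{j>i}\big[\min(1,\mu_i-\mu_j)+\min(1,\mu_i+\mu_j)\big]+\min(1,\mu_i).$$
Hence $\omega(\mu)\leq-(m-1)\sum_i\min(1,\mu_i)$. This is (C) when $m\geq2$, and completes the proof of Theorem 1.2.3.1. □

If $m=0$, then $2\mu_s\leq1$, and the same inequality holds without its last term. So $\kappa=0$ in both split cases, and $S_h(T)\ll T^{c+\varepsilon}$ there.

### 2.7 Proof of Theorem 1.2.4.1

**2.7.1. A cuspidal cycle.** — After conjugating by $GL(n,\mathbb Q)$, we may assume
$$H=\{g\in SL(n): g\sigma(g)=1\},\qquad\sigma(g)=J\,{}^tg\,J,$$
where $J$ is the antidiagonal matrix of ones. Take $K=SO(n)$. Let $N$ be the upper unipotent group, and write $e(x)=e^{2\pi ix}$.

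Fix an odd prime $p$. Let $I\subset SL(n,\mathbb Z_p)$ be the group of matrices that are upper unipotent modulo $p$. It carries the character
$$\chi(\gamma)=e\Big(\frac{\gamma_{12}+\dots+\gamma_{n-1,n}}p+\frac{\gamma_{n1}}{p^2}\Big),$$
which is one of the affine generic characters of Gross and Reeder [GR10]. It has order $p$, and $\chi\circ\sigma=\chi$. So $\chi(\gamma\sigma(\gamma))=\chi(\gamma)^2$, and $\chi$ is trivial on $I\cap H$.

Let $\Gamma_1$ be the group of $\gamma\in SL(n,\mathbb Z)\cap I$ with $\gamma\equiv1\bmod4$, and let $\Gamma$ be the kernel of $\chi$ on $\Gamma_1$. Put
$$\delta=\sum_{\gamma\in\Gamma_1/\Gamma_1\cap H}\chi(\gamma)\,\delta_{\gamma Y},\qquad \delta^+=\sum_{\gamma\in\Gamma_1/\Gamma_1\cap H}\delta_{\gamma Y}.$$

**Lemma 2.7.1.1.** — *We have $S_h(T)=\|k_T\delta\|^2$.*

**Proof.** — The function $k_T\delta$ transforms under $\Gamma_1$ by $\chi$. By (2.4.1.2), it is enough to show that every compactly supported test function with this transformation law is cuspidal. For this it suffices that $\chi$ be non-trivial on $\Gamma_1\cap U$ for the unipotent radical $U$ of each maximal $\mathbb Q$-parabolic subgroup.

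By strong approximation for $U$, we may replace $\Gamma_1\cap U$ by $I\cap U(\mathbb Q_p)$. Every $I$-orbit on a Grassmannian over $\mathbb Q_p$ contains a coordinate subspace. So we may assume that $U$ is attached to the span of the $e_i$ with $i$ in a non-empty proper subset $S$ of $\mathbb Z/n\mathbb Z$.

Choose $i\in S$ with $i+1\notin S$. Then $I\cap U(\mathbb Q_p)$ contains $1+E_{i,i+1}$ if $i\neq n$, and $1+pE_{n1}$ if $i=n$. The character $\chi$ is non-trivial on these elements. □

**2.7.2. The cycle in the cusp.** — Write $x\in X$ as $u(x)e^{\mathrm b(x)}o$, with $u(x)\in N(\mathbb R)$ and $\mathrm b(x)$ diagonal. The map $\mathrm b$ is $1$-Lipschitz. Let
$$\psi(u)=e\Big(\frac1p\sum_iu_{i,i+1}\Big).$$
This is a character of $N(\mathbb R)$, trivial on $(N\cap H)(\mathbb R)$.

Put $\mu_0=\operatorname{diag}(\frac{n-1}2,\dots,\frac{1-n}2)\in\mathfrak a_H$, and
$$\mathcal R_y=\{x\in X:|\mathrm b(x)-\mu_0\log y|\leq2\}.$$
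For large $y$, the quotient $(\Gamma\cap N)\backslash\mathcal R_y$ embeds in $\Gamma\backslash X$. It leaves every compact set as $y\to\infty$.

**Lemma 2.7.2.1.** — *Let $y$ be large. If $\gamma\in\Gamma_1$ and $\gamma Y$ meets $\mathcal R_y$, then $\gamma Y=vY$ for some $v\in N(\mathbb Z)$ with $\psi(v)=\chi(\gamma)$.*

**Proof.** — We may translate by $\Gamma\cap N$, and so assume that $\gamma Y$ contains a point within bounded distance of $y^{\mu_0}o$. The integral matrix $\xi=\gamma J\,{}^t\gamma$ then satisfies $\xi_{ij}\ll y^{n+1-i-j}$. So $s=\xi J=\gamma\sigma(\gamma)$ is upper triangular. It is integral, of determinant one and congruent to $1$ modulo $4$, hence unipotent.

The binomial series gives a square root $v\in N(\mathbb Z)$ of $s$. Since $\sigma(s)=s$, we have $\sigma(v)=v$. Thus $v\sigma(v)=\gamma\sigma(\gamma)$, that is, $v^{-1}\gamma\in H$. Finally $\psi(v)^2=\chi(s)=\chi(\gamma)^2$, and $p$ is odd. □

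Since $Y=(N\cap H)(\mathbb R)e^{\mathfrak a_H}o$, the lemma has two consequences.

- On $\mathcal R_y$ we have $\delta=\psi(u(x))\,\delta^+$.
- The image of $\delta^+$ under $\mathrm b:(\Gamma\cap N)\backslash\mathcal R_y\to\mathfrak a$ is the measure $C e^{-\varrho_H(\mu)}d\mu$ on $\mathfrak a_H$, restricted to the ball, where $C>0$ is independent of $y$.

**2.7.3. The extra mass.** — Take $h(0)=1$, and put $y=\varepsilon T$ for a small fixed $\varepsilon>0$. Let $\theta\geq0$ be a Lipschitz function on $\mathfrak a$, supported in the unit ball, with $\theta(0)=1$. On $(\Gamma\cap N)\backslash\mathcal R_y$ define
$$\varphi(x)=\psi(u(x))\,\theta\big(\mathrm b(x)-\mu_0\log y\big)\,\mathbf 1_{\operatorname{dist}(\mathrm b(x),\,\mathfrak a_H)\leq R/T}\,.$$
Define $\varrho_G$ like $\varrho_H$, using the weights of $\mathfrak g$. Since $\mathfrak a_H$ has codimension $n-1-\lfloor n/2\rfloor$ in $\mathfrak a$,
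$$\|\varphi\|^2\ll y^{-\varrho_G(\mu_0)}\,T^{-(n-1-\lfloor n/2\rfloor)}.$$

On $\mathcal R_y$, the gradient of $\psi(u(x))$ is $O(y)$. Moreover $\int k_T=1+O(1/T)$ and $\int|k_T|=O(1)$. So, at points of $\mathcal R_y$ in the support of $\delta^+$,
$$k_T^*\varphi(x)=\psi(u(x))\Big(\theta\big(\mathrm b(x)-\mu_0\log y\big)+O(\varepsilon+1/T)\Big),$$
and $k_T^*\varphi$ vanishes outside $\mathcal R_y$. For $\varepsilon$ small and $T$ large, § 2.7.2 therefore gives
$$|\langle\varphi,k_T\delta\rangle|\gg y^{-\varrho_H(\mu_0)}.$$

The weights listed in § 2.6.4 give $\varrho_G(\mu_0)-2\varrho_H(\mu_0)=\lfloor n^2/4\rfloor$. Also
$$c=\tfrac{n(n+1)}2-1-\lfloor n^2/4\rfloor=\lfloor n^2/4\rfloor+n-1-\lfloor n/2\rfloor .$$
By Cauchy–Schwarz,
$$\int_{(\Gamma\cap N)\backslash\mathcal R_y}|k_T\delta|^2\gg_\varepsilon T^c .\tag{2.7.3.1}$$

On the other hand, pair $k_T\delta$ with $k_T\eta$, for $\eta\in\mathcal D_c$ close to $\delta$. Corollary 2.3.5.1 with $a=1$ and Cauchy–Schwarz show that a suitable fixed compact set carries mass at least $(\mathcal I(h)\|\delta\|^2-\varepsilon')T^c$ for large $T$, where $\varepsilon'>0$ is arbitrary. This set is eventually disjoint from the region in (2.7.3.1). By Lemma 2.7.1.1,
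$$\liminf T^{-c}S_h(T)>\mathcal I(h)\|\delta\|^2 .$$
If (1.2.2.1) held, partial summation would give $T^{-c}S_h(T)\to\mathcal I(h)\|\delta\|^2$ for the radial functions $h$ of § 2.2.2. This contradiction proves the theorem. □
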